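# Regressions with a mismeasured continuous covariate: Completeness does not imply identification

Claude

*Autonomous unpublished manuscript*

**Abstract.** The identification theorem of Hu and Schennach (2008) underlies Schennach's (2013) treatment of Berkson errors and much of the literature on continuous latent variables. We show that it is false. Under all of its assumptions, even with real-analytic densities and three complete measurements, a U-shaped regression function and its negative can generate the same data. The failure is generic: for a residual set of error distributions, the data impose locally only three moment restrictions on the regression function and the latent density. The cause is that the operator being diagonalized need not be closable. We prove identification when it is closable, and also when the candidate models are comparably ill-posed. As an application, we identify Berkson regressions with outcomes that may be discrete, nonseparable and nonmonotone.

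## 1. Introduction

A covariate $X^*$ that cannot be recorded, such as a person's exposure to a pollutant, often leaves three traces in the data: an outcome $Y$, a proxy $X$ and an instrument $Z$. The error in the proxy may be classical, it may be of the Berkson type $X^*=X+\Delta X^*$, or it may have no simple structure. When the three observed variables are independent given $X^*$, one hopes to recover from them both the distribution of $X^*$ and its effect on $Y$.

This can be done under rank conditions when $X^*$ takes finitely many values [Kruskal (1977), Allman, Matias and Rhodes (2009)], and by Fourier methods in models with additive independent errors [Kotlarski (1967), Gassiat, Le Corff and Lehéricy (2022)]. For a continuous $X^*$ with general errors, the standard result is Theorem 1 of Hu and Schennach (2008), hereafter HS. It asserts that the rank conditions can be replaced by injectivity of integral operators, that is, by completeness.

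Schennach (2013) gives two proofs that an instrument identifies a nonparametric regression with Berkson errors. One invokes the HS theorem and the other invokes its central step. The theorem or its argument is also used for skill formation [Cunha, Heckman and Schennach (2010)], dynamic models [Hu and Shum (2012), Arellano, Blundell and Bonhomme (2017)] and causal inference with proxies [Deaner (2023), Guo et al. (2026)]. It is regarded as the continuous version of Kruskal's theorem under injectivity [Hu (2025)]. We know of no earlier counterexample. Negative results such as that of Cui and Xu (2026) concern measurements that are not complete.

This paper disproves the HS theorem and shows that its failure is the typical case. For generic error distributions, completeness does not shrink the set of regression functions and latent densities allowed by conditional independence and centering. The same is true in explicit examples with truncated normal or Laplace errors. We then give two conditions under which identification does hold, one of which involves only the observed distribution. Finally, we prove an identification theorem for Berkson errors that places no functional form on the outcome equation.

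Our first construction is a back-and-forth argument in the manner of Cantor, with complete kernels built from orthogonal series as in Andrews (2017). The second takes from Nash (1954) the idea of correcting an error by rapid oscillations, and combines it with Baire's theorem as in De Lellis and Székelyhidi (2009). Results for finitely supported $X^*$ are unaffected. Results that rely on HS but impose further structure may well be true, but they need another proof.

## 2. Model and framework

The variables $X,Y,Z,X^*$ take values in Euclidean spaces and have supports $\mathcal X,\mathcal Y,\mathcal Z,\mathcal X^*$. A *model* is a joint distribution of the four, and only $(X,Y,Z)$ is observed. We write $t$ for a value of $X^*$ and $g(t)=E[Y|X^*=t]$ for the regression function. Tildes mark the objects of a second model. The following assumption is maintained throughout.

**Assumption 2.1.** Given $X^*$, the variables $X$, $Y$ and $Z$ are mutually independent.

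When densities exist, let $f$ be the density of $X^*$, and let the *kernels* $k_1,k_2,k_3$ be the conditional densities of $X,Y,Z$ given $X^*$. The observed density is
$$p(x,y,z)=\int k_1(x|t)\,k_2(y|t)\,k_3(z|t)\,f(t)\,dt.\tag{2.1}$$
Let $F_{V|V'}$ be the integral operator with kernel $f_{V|V'}$. The remaining hypotheses of HS are as follows. (Their $x$ is our $Z$, and their $z$ is our $X$.)

**Assumption 2.2.** The joint density of $(X,Y,Z,X^*)$ is bounded, as are all its marginal and conditional densities. The variable $Y$ may be discrete.

**Assumption 2.3.** $F_{Z|X^*}$ and $F_{X|Z}$ are injective on $L^1$, or at least on the bounded functions in $L^1$.

**Assumption 2.4.** Distinct values of $X^*$ give distinct conditional distributions of $Y$.

**Assumption 2.5.** A known functional $M$, such as the mean, satisfies $M[k_3(\cdot|t)]=t$ for all $t$.

Theorem 1 of HS states that, under Assumptions 2.1–2.5, $p$ determines $f_{Y|X^*}$, $f_{Z|X^*}$ and $f_{X^*|X}$. A later version replaces $F_{X|Z}$ by $F_{X|X^*}$ in Assumption 2.3 [Schennach (2020), Deaner (2023)]. Our counterexamples satisfy both versions and belong to the following class.

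**Definition 2.1.** A model is *regular* if $\mathcal X,\mathcal Z,\mathcal X^*$ are compact intervals, $\mathcal Y$ is a compact interval or $\{0,1\}$, the functions $f,k_1,k_2,k_3$ are continuous and strictly positive, and $E[Z|X^*]=X^*$. A kernel $k_j$ is *injective* if no nonzero finite signed measure $\rho$ satisfies $\int k_j(\cdot|t)\,d\rho(t)=0$.

Regular models satisfy Assumptions 2.2 and 2.5. Integrals over $\{0,1\}$ are understood as sums.

The letters $\varphi,\chi,\psi$ denote bounded Borel functions. Put
$$A\varphi(t)=E[\varphi(X)|X^*=t],\quad w_\chi(t)=E[\chi(Y)|X^*=t],\quad B\psi(t)=E[\psi(Z)|X^*=t],$$
and $B^*u=E[u(X^*)|Z=\cdot\,]$. Assumption 2.1 gives
$$\big(E[\varphi(X)|Z],\ E[\varphi(X)\chi(Y)|Z]\big)=\big(B^*A\varphi,\ B^*(w_\chi A\varphi)\big).\tag{2.2}$$

**Definition 2.2.** Let $\Gamma_\chi\subset L^1(P_Z)\times L^1(P_Z)$ be the set of pairs (2.2) as $\varphi$ varies. It is *closable* if its closure contains no pair $(0,m)$ with $m\ne0$.

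The set $\Gamma_\chi$ depends only on the observed distribution. If $B^*$ is injective, it is the graph of a restriction of $B^*w_\chi(B^*)^{-1}$. Up to a factor $f_Z$ and integration against $\chi$, this is the operator $F_{y;Z|X}F_{Z|X}^{-1}$ that HS and Schennach (2013) diagonalize.

## 3. Nonidentification

In a regular model, the moments $E[Z]$, $E[Y]$ and $E[YZ]$ depend only on $f$ and $g$. Two regular models with the same $p$ therefore satisfy
$$\int tf=\int t\tilde f,\qquad \int gf=\int\tilde g\tilde f,\qquad \int tgf=\int t\tilde g\tilde f.\tag{3.1}$$
Our first result shows that the assumptions of HS can leave everything else undetermined.

**Theorem 3.1.** *Let $f,\tilde f$ be continuous positive densities on a compact interval, and let $g,\tilde g$ be polynomials of degree at least two that satisfy (3.1). Then $(f,g)$ and $(\tilde f,\tilde g)$ belong to two regular models with the same observed density. The models can be chosen so that, in each of them:*

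*(i) all three kernels are real-analytic and injective;*

*(ii) $F_{X|Z}$ and $F_{Z|X}$ are injective on $L^1$;*

*(iii) the Berkson centering $E[X^*|X]=X$ holds.*

*In particular, Theorem 1 of HS is false.*

**Example 3.1.** Let $f=\tilde f$ be uniform on $[-1,1]$, and let $g(t)=t^2-1/3$ and $\tilde g=-g$. No relabeling of $X^*$ reconciles the two models, because $g(X^*)$ and $-g(X^*)$ have different distributions.

The kernels in Theorem 3.1 are built for the purpose. We next consider data generated by a given model. Let $\mathcal V(\mathcal Y,\mathcal Z)$ be the separable Banach space of functions of the form $\sum_i\alpha_i(y)\beta_i(z)$, with continuous factors and $\sum_i\|\alpha_i\|_\infty\|\beta_i\|_\infty<\infty$. The norm is the infimum of this sum over all representations. Other spaces $\mathcal V$, with two or three variables, are defined likewise.

**Assumption 3.1.** The functions $p(x,\cdot,\cdot)$, $x\in\mathcal X$, span a dense subspace of $\mathcal V(\mathcal Y,\mathcal Z)$. The functions $p(\cdot,\cdot,z)$, $z\in\mathcal Z$, span a dense subspace of $\mathcal V(\mathcal X,\mathcal Y)$.

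This is itself a completeness condition, now on the observed variables. In a regular model it makes $F_{X|Z}$ injective: if $F_{X|Z}r=0$, the functional $\Phi\mapsto\iint\Phi\, r/f_Z\,dy\,dz$ annihilates every $p(x,\cdot,\cdot)$. Hence a regular model satisfying Assumption 3.1, with injective $k_1,k_3$ and one-to-one $g$, meets all the assumptions of HS.

**Theorem 3.2.** *Consider a regular model with latent density $f$, regression function $g$ and observed density $p$.*

*(i) Under Assumption 3.1, its kernels are uniform limits of the kernels of regular models that have the same $p$, $f$ and $g$ and have injective $k_1$ and $k_3$.*

*(ii) Under Assumption 3.1, there is $\delta>0$ with the following property. Let a continuous positive density $\tilde f$ and a continuous function $\tilde g$ on $\mathcal X^*$ satisfy (3.1) and*
$$\|\tilde f-f\|_{L^1}+\|\tilde g-g\|_\infty<\delta.$$
*Then $(\tilde f,\tilde g)$ belongs to a regular model with observed density $p$ and with injective $\tilde k_1$ and $\tilde k_3$.*

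*(iii) Suppose that $1,t,g,tg$ are linearly independent. Give the uniform topology to the kernel triples of all regular models with these supports and this $f$ and $g$. Those for which Assumption 3.1 holds and $k_1,k_3$ are injective contain a dense $G_\delta$ set.*

Part (i) says that injectivity excludes no pair $(f,g)$. Part (ii) describes the identified set near the truth exactly: it is cut out by the three equations (3.1). Part (iii) says that this situation is generic whenever $g$ is not a ratio of two affine functions. It applies, for instance, to logit and probit regressions. The alternative kernels in this theorem are only asserted to be continuous, but Theorem 3.1 shows that requiring smoothness does not restore the HS theorem.

**Example 3.2.** Given $\vartheta\in[1,2]$, let $X$ and $Z$ be $N(\vartheta,1)$ and let $Y$ be $N(\vartheta^{\sqrt2},1)$, each truncated to an arbitrary fixed interval $[-R,R]$. Let $X^*=E[Z|\vartheta]$, which is strictly increasing in $\vartheta$, have any continuous positive density. This model satisfies Assumptions 2.1–2.5 and 3.1, and it is not identified under them. The same holds for binary $Y$ if $P(Y=1|\vartheta)\in(0,1)$ is continuous, strictly increasing and not real-analytic on $(1,2)$.

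The proofs are in the Appendix. The idea behind Theorem 3.1 is to enlarge two finite-rank models in turn. A function added to one model imposes only finitely many linear equations on its counterpart in the other, and these can always be solved. In the limit both models are complete. For Theorem 3.2, we perturb a kernel to bring it closer to injectivity. We then cancel the resulting change in $p$ by small, rapid oscillations in $t$.

The defect in the argument of HS is its appeal to a uniqueness theorem for spectral decompositions [Dunford and Schwartz (1971), Theorem XV.4.5]. That theorem concerns bounded operators with bounded spectral projections. Boundedness of the eigenvalues $w_\chi$ does not supply these properties, because $(B^*)^{-1}$ is unbounded.

Under Assumption 3.1, in fact, $\Gamma_\chi$ is *dense* in $L^1(P_Z)^2$ unless $\chi(Y)$ is constant. Indeed,
$$\Phi\mapsto\Big(\int\Phi\,dy,\ \int\chi\Phi\,dy\Big)\Big/f_Z$$
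maps $\mathcal V(\mathcal Y,\mathcal Z)$ continuously onto $C(\mathcal Z)^2$, and it maps the dense subspace $\{\int\varphi p\,dx\}$ onto $\Gamma_\chi$. Every function is then a limit of approximate eigenfunctions, for every eigenvalue.

## 4. Identification

We now give a replacement for the HS theorem. It requires neither densities nor compact supports, and the variables may have any dimensions.

**Assumption 4.1.** If $u(X^*)$ is integrable and either $E[u(X^*)|X]=0$ or $E[u(X^*)|Z]=0$, then $u(X^*)=0$ almost surely.

**Assumption 4.2.** For a finite or countable family $(\chi_i)$, the map $W=(w_{\chi_i})_i$ is one-to-one on $\mathcal X^*$.

Assumption 2.4 implies Assumption 4.2, with indicators of rational rectangles as the $\chi_i$. A single function often suffices.

**Theorem 4.1.** *Let two models with the same observed distribution satisfy Assumption 4.1, and let the first satisfy Assumption 4.2. Suppose that one of the following holds:*

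*(a) every $\Gamma_{\chi_i}$ is closable;*

*(b) for some constant $C$, $E[(\tilde A\varphi)(\tilde X^*)^2]\le C\,E[(A\varphi)(X^*)^2]$ for all $\varphi$, or the same holds with the two models interchanged.*

*Then there is a Borel map $S$, one-to-one on a set of probability one, such that $(S(\tilde X^*),X,Y,Z)$ has the distribution of $(X^*,X,Y,Z)$. If both models satisfy Assumption 2.5, or both have an integrable latent variable with $E[X^*|X]=X$, then they coincide.*

Under (a), the model is unique among all complete models, up to relabeling. Theorems 3.2 and 4.1(a) thus treat opposite extremes of one observable object. Identification holds when the closure of $\Gamma_\chi$ is a graph. Under Assumption 3.1 that closure is the whole space, and identification fails. For finitely supported $X^*$, the set $\Gamma_\chi$ is finite-dimensional and so already closed, which is why the issue does not arise there.

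By the Hahn–Banach theorem, $(0,m)$ lies in the closure of $\Gamma_\chi$ exactly when $E[\psi(Z)m(Z)]=0$ for every $\psi$ such that
$$E[\chi(Y)\psi(Z)\,|\,X]=E[\psi'(Z)\,|\,X]\tag{4.1}$$
has a bounded solution $\psi'$. Closability therefore means that such functions $\psi$ separate the points of $L^1(P_Z)$. Equation (4.1) is a bridge equation of the kind used by Miao, Geng and Tchetgen Tchetgen (2018).

Condition (b) holds, for example, among models in which $X$ and $Z$ are replicates with the same kernel. Both of its expectations then equal $E[\varphi(X)\varphi(Z)]$.

**Example 4.1.** Suppose the true model has $Z=X^*+\Delta Z$ in $\mathbb R^d$, with $\Delta Z$ independent of $X^*$ and $|Ee^{is\cdot\Delta Z}|\ge c(1+|s|)^{-\beta}$. If each $w_{\chi_i}$ has bounded derivatives on $\mathbb R^d$ up to an integer order $m>\beta+d/2$, then (a) holds. The competing models need not have additive errors.

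Some smoothness of the outcome equation is necessary here.

**Example 4.2.** Given $\vartheta\in[0,1]$, let $X$ and $Z$ have densities proportional to $e^{-|v-\vartheta|}$ on $[0,1]$. Let $X^*=E[Z|\vartheta]$ have a continuous positive density. Let $Y$ be binary, with $w(\vartheta)=P(Y=1|\vartheta)\in(0,1)$ strictly increasing and continuously differentiable.

If $w'$ has bounded variation, the model is unique among regular models with injective $k_1,k_3$. If $w'$ has unbounded variation on every interval, Assumption 3.1 holds and the model is not identified. So two continuous derivatives suffice, and no Hölder order below two does.

We do not have a necessary and sufficient condition covering all cases between the two extremes.

## 5. Application to Berkson errors

The model of Schennach (2013) is
$$Y=g(X^*)+\Delta Y,\qquad X^*=X+\Delta X^*,\qquad Z=h(X^*)+\Delta Z,$$
with $g$ and $h$ one-to-one and with $X,\Delta X^*,\Delta Y,\Delta Z$ independent. The alternative models of Section 3 are not required to have this form. They show that the step on which her proofs rely is invalid, but they do not refute her theorem. We give a new argument that retains only the middle equation and Assumption 2.1.

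**Assumption 5.1.** $X^*=X+\Delta X^*$ in $\mathbb R^d$, where $X$ has an almost everywhere positive density and is independent of $\Delta X^*$. For some unknown $\alpha>0$, $\beta\in\mathbb R$ and $\gamma\ge0$, the function
$$|Ee^{is\cdot\Delta X^*}|\,(1+|s|)^{\beta}\exp(\gamma|s|^\alpha)$$
is bounded and bounded away from zero.

These are the usual ordinary smooth and supersmooth errors [Fan (1991)]. On the line they include the normal, Laplace, logistic, gamma and Student laws.

**Assumption 5.2.** The functions $B\psi$ that belong to $L^2(\mathbb R^d)$ are dense in that space.

**Assumption 5.3.** There is no $a\ne0$ such that the laws of $Y$ given $X^*=t$ and given $X^*=t+a$ agree for almost all $t$.

**Example 5.1.** An additive instrument $Z=h(X^*)+\Delta Z$ satisfies Assumption 5.2 if $h$ is one-to-one, the characteristic function of $\Delta Z$ has no zeros, and $q(h)(1+|h|^2)^{-N}$ is square integrable and almost everywhere nonzero for some polynomial $q$ and integer $N$. The last condition holds whenever $|h(t)|$ grows at least like a positive power of $|t|$. It also holds for $h(t)=\ln(1+e^{2t})$.

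**Theorem 5.1.** *Let two models satisfying Assumptions 5.1–5.3 have the same observed distribution. Then, for some $c\in\mathbb R^d$, $(\tilde X^*-c,X,Y,Z)$ has the distribution of $(X^*,X,Y,Z)$. Any centering of $\Delta X^*$ therefore identifies the model.*

The outcome may be binary, its error need not be additive, and aperiodicity replaces the requirement that $g$ be one-to-one. In particular, a scalar outcome suffices for a vector of mismeasured covariates. Whether Theorem 3.1 of Schennach (2013) holds without our support, tail and growth conditions is not settled here.

## Appendix: Proofs

Besides elementary functional analysis, we use three classical facts.

- *Lusin–Souslin.* A one-to-one Borel map between standard Borel spaces has a Borel left inverse.
- *Wiener.* The translates of an integrable function whose Fourier transform has no zeros span a dense subspace of $L^1(\mathbb R^d)$.
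- *Fejér.* If $s$ is continuous and $1$-periodic, and $G$ is a continuous map from a compact interval to a Banach space, then $\int s(Nt)G(t)\,dt\to\int_0^1s\cdot\int G$ as $N\to\infty$. (Approximate $G$ by step functions.)

### Proof of Theorem 3.1

*Step 1: matching triple products.* A *system* consists of three finite lists of pairs of polynomials $(u_{jn},\tilde u_{jn})$, with $j=1,2,3$ and $n=0,1,\ldots,$ that have two properties.

(P1) $\int u_{1l}u_{2m}u_{3n}f=\int\tilde u_{1l}\tilde u_{2m}\tilde u_{3n}\tilde f$ for all $l,m,n$.

(P2) For each $i\ne j$, the products $u_{im}u_{jn}$, indexed by $(m,n)$, are linearly independent, and so are the products $\tilde u_{im}\tilde u_{jn}$.

Start with $(1,1)$ in the first list, $(1,1),(g,\tilde g)$ in the second, and $(1,1),(t,t)$ in the third. Then (P1) follows from (3.1). Property (P2) holds because $1,t,g,tg$ have distinct degrees, and likewise for $\tilde g$.

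Given a system, let $D$ exceed the degree of every product of two of its polynomials. We claim that every polynomial $u$ of degree greater than $D$ has a partner $\tilde u$ such that $(u,\tilde u)$ can be appended to the first list. Property (P1) requires
$$\int\tilde u\,\tilde u_{2m}\tilde u_{3n}\tilde f=\int u\,u_{2m}u_{3n}f\qquad\text{for all }m,n.$$
By (P2), the products $\tilde u_{2m}\tilde u_{3n}$ have a nonsingular Gram matrix, so there is a solution in their span. Add to it an orthogonal polynomial for the weight $\tilde f$ of degree greater than $D$. The resulting $\tilde u$ still solves the equations and has degree greater than $D$.

A violation of (P2) would now read $uv=v'$, or the same with tildes, where $v\neq0$ is in the span of another list and $v'$ is in the span of the old products. Comparing degrees rules this out, and the claim follows.

The same argument applies to each list, and with the two models interchanged. Polynomials of degree greater than $D$ are dense in $C(\mathcal X^*)$. We may therefore cycle through the six possibilities and obtain infinite lists satisfying (P1) and (P2) such that each of the six sequences $(u_{jn})_n$, $(\tilde u_{jn})_n$ is dense in $C(\mathcal X^*)$. At the first step, take $u_{11}$ so close to $t$ that $\operatorname{Cov}(X^*,u_{11}(X^*))>0$ under $f$.

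*Step 2: the kernels.* Let $P_n$ be the Legendre polynomials, so that $|P_n|\le1$ on $[-1,1]$. Choose $R\ge6\max_j\max(\|u_{j1}\|_\infty,\|\tilde u_{j1}\|_\infty)$. For $v\in[-R,R]$, set
$$k_j(v|t)=\frac1{2R}+\frac{3v}{2R^3}u_{j1}(t)+\sum_{n\ge2}\epsilon_nP_n(v/R)\,u_{jn}(t),\tag{A.1}$$
and define $\tilde k_j$ from the $\tilde u_{jn}$ with the same $\epsilon_n$. Put
$$d_{jN}=\min\Big\{\Big\|\sum_{n\le N}c_nu_{jn}\Big\|_\infty:\ \max_{n\le N}|c_n|=1\Big\}.$$
These numbers are positive by (P2) and nonincreasing in $N$.

Fix $0<\eta<1/(4R)$. Choose $\epsilon_n>0$ so small that, for all $j$ and in both models:

- the $n$th term of (A.1) has modulus at most $\eta2^{-n}$ for complex $|v|,|t|\le R+n$;
- $\epsilon_n\|u_{jn}\|_\infty\le2^{-n}d_{jn}$.

The kernels then extend to entire functions. They are positive, since the first two terms add up to at least $1/(4R)$. By orthogonality, $k_j(\cdot|t)$ has integral one and mean $u_{j1}(t)$. Both models are thus regular, with regression functions $g$ and $\tilde g$. Inserting (A.1) in (2.1) and using (P1) term by term shows that they have the same $p$.

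*Step 3: injectivity.* If $\int k_j(\cdot|t)\,d\rho(t)=0$, orthogonality gives $\int u_{jn}\,d\rho=0$ for all $n$. Hence $\rho=0$, which proves (i).

In the other direction, suppose that $\int k_j(v|\cdot)\,d\rho(v)=0$ for a finite signed measure $\rho$ on $[-R,R]$. Then $\sum_nc_nu_{jn}=0$, where $c_n$ is a positive multiple of $\int P_n(v/R)\,d\rho$ and $|c_n|\le\epsilon_n\|\rho\|$ for $n\ge2$. For $N\ge1$,
$$d_{jN}\max_{n\le N}|c_n|\le\Big\|\sum_{n>N}c_nu_{jn}\Big\|_\infty\le2^{-N}d_{jN}\|\rho\|.$$
So all $c_n$ vanish, and $\rho=0$. Now
$$F_{X|Z}r=\int k_1(\cdot|t)f(t)\Big[\int k_3(z|t)\frac{r(z)}{f_Z(z)}\,dz\Big]dt,$$
so the two injectivity properties together show that $F_{X|Z}$ is injective. The same applies to $F_{Z|X}$, which proves (ii).

*Step 4: Berkson centering.* In both models, $E[X^*|X=x]$ equals the observable analytic function $m(x)=E[Z|X=x]$. If the sum in (A.1) were omitted, we would have
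$$m'(x)=\frac{b\operatorname{Cov}(X^*,u_{11}(X^*))}{(1+bx\,E[u_{11}(X^*)])^2}>0,\qquad b=3/R^2.$$
By Cauchy's estimates, the sum and its derivative in $v$ are $O(\eta)$. Hence $m'>0$ on $[-R,R]$ for small $\eta$. Replacing $X$ by $m(X)$ in both models preserves regularity, (i) and (ii), and gives (iii).

Injectivity of $k_2$ implies Assumption 2.4, so both models satisfy Assumptions 2.1–2.5. ∎

### Proof of Theorem 3.2

Let $E_1=C(\mathcal X)$, $E_2=C(\mathcal Y)$ and $E_3=C(\mathcal Z)$. View $k_j$ as a continuous map from $\mathcal X^*$ to $E_j$, and write
$$Q(k)=\int k_1(t)\otimes k_2(t)\otimes k_3(t)\,f(t)\,dt\in\mathcal V(\mathcal X,\mathcal Y,\mathcal Z).$$
Call $k=(k_1,k_2,k_3)$ *normalized* if each $k_j(t)$ has integral one, $k_2(t)$ has mean $g(t)$ and $k_3(t)$ has mean $t$. Positivity is not required. Call $e(x,y,z)$ *balanced* if it is orthogonal to $1,y,z,yz$.

Assumption 3.1 implies that $1,t,g,tg$ are linearly independent. Otherwise, integration against a nonzero combination of $1,z,y,yz$ would annihilate every $p(x,\cdot,\cdot)$. In all three parts of the theorem there are therefore continuous functions $\theta_{lm}$, $l,m\in\{0,1\}$, with
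$$\int\theta_{lm}\,g^{l'}t^{m'}f\,dt=\mathbf 1\{(l,m)=(l',m')\},\qquad l',m'\in\{0,1\}.\tag{A.2}$$
Lemma A.1, proved at the end, shows that any small balanced change $e$ in $Q(k)$ can be produced by a change of order $\|e\|^{1/3}$ in $k$.

On an interval $[a,b]$, put
$$\omega_n(v)=\sqrt{2/(b-a)}\,\cos\big(2\pi n(v-a)/(b-a)\big),\qquad n\ge1.$$
These functions are uniformly bounded, are orthogonal to $1$ and $v$, and satisfy $\int\omega_n^2=1$. Also, $\int\omega_nk_j(t)\to0$ uniformly in $t$, because $k_j(\mathcal X^*)$ is compact in $E_j$. We write $\langle\rho,\alpha\rangle=\int\alpha\,d\rho$.

*Part (i).* Let $\mathcal K$ be the set of strictly positive normalized triples with $Q(k)=p$. It is relatively open in a closed subset of a Banach space, so Baire's theorem applies to it. For $\phi\in C(\mathcal X^*)$ and $\epsilon>0$, let $\mathcal O(\phi,\epsilon)$ be the open set of triples such that
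$$\sup_t|\langle\rho,k_1(t)\rangle-\phi(t)|<\epsilon$$
for some finite signed measure $\rho$ on $\mathcal X$.

Let $\phi$ range over a countable dense set and let $\epsilon=1,1/2,\ldots$. If $k$ lies in all the resulting sets, the functions $\langle\rho,k_1(\cdot)\rangle$ are dense in $C(\mathcal X^*)$, and so $k_1$ is injective. It suffices to prove that each $\mathcal O(\phi,\epsilon)\cap\mathcal K$ is dense in $\mathcal K$. The argument for $k_3$ is identical.

Fix $k\in\mathcal K$ and $0<\eta<1$. By Assumption 3.1, some finite combination $\rho_0$ of point masses makes $\int p\,d\rho_0(x)$ approximate $\int\phi\,k_2\otimes k_3f\,dt$ within $\eta$. That is, with $u(t)=\phi(t)-\langle\rho_0,k_1(t)\rangle$,
$$\Phi=\int u\,k_2\otimes k_3\,f\,dt\qquad\text{satisfies}\qquad\|\Phi\|<\eta.$$
For $\kappa>0$, set
$$k_1'(t)=k_1(t)+\kappa u(t)\omega_n,\qquad \rho=\rho_0+\kappa^{-1}\omega_n\,dx.$$
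Then
$$\langle\rho,k_1'(t)\rangle=\phi(t)+\kappa u(t)\langle\rho_0,\omega_n\rangle+\kappa^{-1}\int\omega_nk_1(t).$$
Give $E_1$ the new norm $|\alpha|_1=\max(\|\alpha\|_\infty,|\langle\rho,\alpha\rangle|)$, and keep the uniform norms on $E_2$ and $E_3$. Taking first $\kappa$ small and then $n$ large, we obtain
$$\|k_1'-k_1\|_\infty\le\eta,\qquad\|\langle\rho,k_1'\rangle-\phi\|_\infty\le\eta,\qquad|\kappa\omega_n|_1\le2.$$
In particular, $|k_1'(t)|_1\le1+\max(\|k_1\|_\infty,\|\phi\|_\infty)$. This bound does not depend on $\eta$ or $\rho$.

The triple $k'=(k_1',k_2,k_3)$ is normalized. The residual $p-Q(k')=-\kappa\omega_n\otimes\Phi$ is balanced and has new norm at most $2\eta$. For small $\eta$, Lemma A.1 gives a normalized $k''$ with $Q(k'')=p$ that lies within $C\eta^{1/3}$ of $k'$ in the new norms, with $C$ independent of $\eta$ and $\rho$. Therefore both $\|k''-k\|_\infty$ and $\|\langle\rho,k_1''\rangle-\phi\|_\infty$ are at most $\eta+C\eta^{1/3}$. For small $\eta$, the triple $k''$ is positive and belongs to $\mathcal O(\phi,\epsilon)$.

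*Part (ii).* Choose $\ell\in E_2$ with $\int\ell=0$ and $\int y\ell=1$. The triple $(k_1,\,k_2+(\tilde g-g)\ell,\,k_3)$ is normalized for $\tilde g$. With latent density $\tilde f$, it generates a function that differs from $p$ by $O(\delta)$ in norm. The difference is balanced by (3.1).

Replacing $(f,g)$ by $(\tilde f,\tilde g)$ changes the matrix in (A.2) by $O(\delta)$. For small $\delta$, uniformly bounded linear combinations of the $\theta_{lm}$ therefore satisfy (A.2) for $(\tilde f,\tilde g)$. Lemma A.1 yields kernels within $O(\delta^{1/3})$ of $k$ that generate $p$ exactly. They are positive for small $\delta$. Now apply part (i) to this model.

*Part (iii).* Work in the Baire space of all positive normalized triples. Each $\mathcal O(\phi,\epsilon)$ is dense there. To see this, replace $k_1(t)$ by $k_1(t)+\kappa\phi(t)\omega_n$ and take $\rho=\kappa^{-1}\omega_n\,dx$, with $\kappa$ small and then $n$ large.

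For $\Phi\in\mathcal V(\mathcal Y,\mathcal Z)$, consider the open set of triples such that $\|\int Q(k)\,d\rho(x)-\Phi\|<\epsilon$ for some $\rho$. Given $k$ and small $\kappa$, Lemma A.1 provides triples $k^{(n)}$ within $O(\kappa^{1/3})$ of $k$, uniformly in $n$, with $Q(k^{(n)})=Q(k)+\kappa\omega_n\otimes\Phi$. As $n\to\infty$,
$$\kappa^{-1}\int\omega_n\,Q(k^{(n)})\,dx\to\Phi.$$
This open set is therefore dense as well. Note that $\int Q(k)\,d\rho(x)$ lies in the closed span of the functions $Q(k)(x,\cdot,\cdot)$. Intersecting countably many of these sets, and their analogues for $Z$, proves the claim. ∎

### Proof of Theorem 4.1

Write $w_i=w_{\chi_i}$. We first show that, for bounded $u,\tilde u$ and every $i$,
$$B^*u=\tilde B^*\tilde u\quad\Longrightarrow\quad B^*(w_iu)=\tilde B^*(\tilde w_i\tilde u).\tag{A.3}$$
By Assumption 4.1 and the Hahn–Banach theorem, the ranges of $A$ and $B$ are dense in $L^1(P_{X^*})$ and in $L^2(P_{X^*})$. The same holds in the second model.

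Suppose (a) holds. Approximating $u$ by functions $A\varphi$ in (2.2) shows that $(B^*u,B^*(w_iu))$ lies in the closure of $\Gamma_{\chi_i}$. So does $(\tilde B^*\tilde u,\tilde B^*(\tilde w_i\tilde u))$, since $\Gamma_{\chi_i}$ is common to the two models. Subtracting the two pairs gives (A.3).

Suppose (b) holds. As (A.3) is symmetric in the two models, we may assume the inequality as written. Then $A\varphi\mapsto\tilde A\varphi$ extends to a bounded operator $J:L^2(P_{X^*})\to L^2(P_{\tilde X^*})$. By (2.2) and continuity,
$$B^*u=\tilde B^*Ju,\qquad B^*(w_iu)=\tilde B^*(\tilde w_iJu).$$
If $B^*u=\tilde B^*\tilde u$, injectivity of $\tilde B^*$ gives $\tilde u=Ju$, and (A.3) follows.

Now take $u=w_\chi A\varphi$ and $\tilde u=\tilde w_\chi\tilde A\varphi$. They satisfy the premise of (A.3) by (2.2). Applying (A.3) repeatedly gives, for every polynomial $q$ in finitely many coordinates,
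$$E[q(W(X^*))\varphi(X)\chi(Y)\psi(Z)]=E[q(\tilde W(\tilde X^*))\varphi(X)\chi(Y)\psi(Z)].$$
Both $W$ and $\tilde W$ take values in a countable product of compact intervals. By the Stone–Weierstrass theorem, $(W(X^*),X,Y,Z)$ and $(\tilde W(\tilde X^*),X,Y,Z)$ have the same distribution. Let $G$ be a Borel left inverse of $W$. Then $S=G\circ\tilde W$ gives the asserted equality of distributions.

It follows that $v=\tilde B\psi-(B\psi)\circ S$ satisfies $E[v(\tilde X^*)\varphi(X)]=0$ for all $\varphi$, because each of its two terms contributes $E[\psi(Z)\varphi(X)]$. By completeness,
$$\tilde B\psi=(B\psi)\circ S\quad\text{almost surely}.\tag{A.4}$$
The range of $\tilde B$ is dense, so every bounded function of $\tilde X^*$ is almost surely a function of $S(\tilde X^*)$. Hence $S$ is one-to-one on a set of probability one.

Under Assumption 2.5, (A.4) gives $t=M[\tilde k_3(\cdot|t)]=M[k_3(\cdot|S(t))]=S(t)$ almost surely. Under Berkson centering, $E[S(\tilde X^*)-\tilde X^*|X]=0$, and completeness gives the same conclusion. ∎

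### Proof of Theorem 5.1

Let $\mu,\tilde\mu$ be the laws of the two Berkson errors, and write $\hat\mu(s)=\int e^{is\cdot t}d\mu(t)$. By Assumption 5.1, either $\hat{\tilde\mu}/\hat\mu$ or its reciprocal is bounded. Interchanging the models if necessary, suppose that $r=\hat{\tilde\mu}/\hat\mu$ is bounded.

Let $R$ be the Fourier multiplier with symbol $r$ on $L^2(\mathbb R^d)$. It is bounded, commutes with translations and has dense range. Let $\mathcal U$ be the set of functions $\kappa*\mu$ with $\kappa$ a Schwartz function. Then $R(\kappa*\mu)=\kappa*\tilde\mu$.

A function $F\in L^\infty+L^2$ that is orthogonal to $\mathcal U$ vanishes. Indeed, let $\nu$ be the standard Gaussian density. The bounded function $F*\nu$ is orthogonal to all translates of $\nu*\mu$. By Wiener's theorem $F*\nu=0$, and so $F=0$. In particular, $\mathcal U$ is dense in $L^2$.

Put $v=B\psi$ and $w=w_\chi$. The function $E[\psi(Z)\chi(Y)|X=x]$ is the same in the two models for almost all $x\in\mathbb R^d$. Integrating it against $\kappa$ gives
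$$\int vw\,u=\int\tilde v\tilde w\,Ru,\qquad u\in\mathcal U.\tag{A.5}$$
Suppose that $\tilde v\in L^2$. Taking $\chi=1$ and using the preceding paragraph gives $v=R'\tilde v$, where $R'$ is the transpose of $R$. For general $\chi$, (A.5) then reads $\int\tilde v\,[R(wu)-\tilde wRu]=0$. Assumption 5.2 and the density of $\mathcal U$ yield
$$R(w_\chi u)=\tilde w_\chi\,Ru,\qquad u\in L^2.\tag{A.6}$$

Since $R$ commutes with translations, (A.6) persists when $w_\chi$ and $\tilde w_\chi$ are both translated, or both convolved with $\nu$. Let $\chi_i$ be the indicators of rational rectangles, and put
$$W(t)=\big((\nu*w_{\chi_i})(t+a)\big)_{i,\ a\in\mathbb Q^d}.$$
If $W(t)=W(t')$, then each $\nu*w_{\chi_i}$ has period $t-t'$, and hence so does each $w_{\chi_i}$. By Assumption 5.3, $W$ is one-to-one.

Consider the bounded Borel functions $H$ such that $R(H(W)u)=H(\tilde W)Ru$ for all $u\in L^2$. They form an algebra that contains the constants and the coordinates and is closed under bounded pointwise limits. It therefore contains all bounded Borel functions. Let $G$ be a Borel left inverse of $W$, and put $S=G\circ\tilde W$. Then, for all $\xi\in\mathbb R^d$,
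$$R(e^{i\xi\cdot t}u)=e^{i\xi\cdot S(t)}Ru.\tag{A.7}$$

Conjugate (A.7) by translation through $a$. As $R$ has dense range, $e^{i\xi\cdot S(t+a)}=e^{i\xi\cdot(S(t)+a)}$ for almost all $t$. Letting $\xi$ range over $\mathbb Q^d$ gives $S(t+a)=S(t)+a$ almost everywhere, for each $a$. By Fubini's theorem, $S(t)=t-c$ almost everywhere, for some constant $c$.

Taking Fourier transforms in (A.7) now gives $r(s)=e^{-i\xi\cdot c}r(s+\xi)$. Since $r$ is continuous and $r(0)=1$, we have $r(\xi)=e^{i\xi\cdot c}$. Thus $\tilde\mu$ is $\mu$ shifted by $c$, and $Ru=u(\cdot-c)$. Finally, (A.5) says that $vw-(\tilde v\tilde w)(\cdot+c)$ is orthogonal to $\mathcal U$, so it vanishes for all $\psi$ and $\chi$. ∎

### Verification of the examples

*Example 3.2.* As a function of $v$, the kernel of $X$ or $Z$ is proportional to $e^{\vartheta v-v^2/2}$. It is injective by uniqueness of Laplace transforms. The regression function is strictly increasing, by the monotone likelihood ratio property.

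Let a continuous functional $\Lambda$ on $\mathcal V(\mathcal Y,\mathcal Z)$ annihilate every $p(x,\cdot,\cdot)$. Injectivity of $k_1$ gives
$$\Lambda(k_2(t)\otimes k_3(t))=0\qquad\text{for all }t.\tag{A.8}$$
The entire function $H(s,\vartheta)=\Lambda(e^{sy-y^2/2}\otimes e^{\vartheta z-z^2/2})$ therefore satisfies $H(\vartheta^{\sqrt2},\vartheta)=0$ on $[1,2]$. By analyticity this holds for all $\vartheta>0$. The exponents $m\sqrt2+n$ are distinct, and only finitely many lie below any bound. Letting $\vartheta\to0$ shows that all Taylor coefficients of $H$ vanish. By the Weierstrass theorem, $\Lambda=0$.

For binary $Y$, the functional $\Lambda$ is a pair of measures $(\rho_0,\rho_1)$. With $w=P(Y=1|\vartheta)$, (A.8) becomes
$$w\,(u_0-u_1)=u_0,\tag{A.9}$$
where $u_y(\vartheta)=\int e^{\vartheta z-z^2/2}d\rho_y(z)$. A continuous ratio of analytic functions is analytic, so $u_0=u_1$. Then both vanish, and $\Lambda=0$.

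In both cases the second half of Assumption 3.1 follows by symmetry. Theorem 3.2(ii), with $\tilde g=g$ and $\tilde f\ne f$, gives a different model satisfying Assumptions 2.1–2.5.

*Example 4.1.* For a Schwartz function $\psi$, the function $w_{\chi_i}B\psi$ lies in the Sobolev space $H^m$. Its Fourier transform multiplied by $(1+|s|)^\beta$ is therefore integrable. Fourier inversion gives a bounded $\psi'$ with $B\psi'=w_{\chi_i}B\psi$, which implies (4.1). Schwartz functions separate the points of $L^1(P_Z)$.

*Example 4.2.* The mean $E[Z|\vartheta]$ is strictly increasing, by the monotone likelihood ratio property. Let $\mathcal D$ be the algebra of primitives of functions of bounded variation on $[0,1]$. The map $\rho\mapsto u=\int e^{-|v-\cdot|}d\rho(v)$ is a bijection from finite signed measures on $[0,1]$ onto $\mathcal D$. Indeed, $u-u''=2\rho$ on $(0,1)$, and atoms at the two endpoints give a basis of the solutions of $u''=u$. In particular, $k_1$ and $k_3$ are injective.

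Suppose $w'$ has unbounded variation on every interval. A functional annihilating every $p(x,\cdot,\cdot)$ leads to (A.9) with $u_0,u_1\in\mathcal D$. Near a point where $u_0\ne u_1$, this would give $w'$ bounded variation. Hence $u_0=u_1=0$, and Assumption 3.1 follows by symmetry.

Suppose instead that $w\in\mathcal D$. For each $\psi$ there is then a measure $\rho$ with $wB\psi=\int k_3(z|\cdot)\,d\rho(z)$. This implies the observable identity
$$\int p(x,1,z)\psi(z)\,dz=\sum_y\int p(x,y,z)\,d\rho(z).$$
In a competing regular model, injectivity of $\tilde k_1$ turns this into $\tilde w\tilde B\psi=\int\tilde k_3(z|\cdot)\,d\rho(z)$. Multiply the premise of (A.3) by $f_Z$, which makes it an identity between continuous functions, and integrate against $\rho$. The result is the conclusion of (A.3) tested against $\psi$. The rest of the proof of Theorem 4.1 applies.

*Example 5.1.* Let $F$ have a smooth, compactly supported Fourier transform. Then so does $qF$. Dividing by the characteristic function of $-\Delta Z$ gives a bounded $\psi$ with $B\psi=(qF)\circ h\in L^2$.

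Let $u\in L^2$ be orthogonal to all these functions, and let $\rho$ be the image under $h$ of the finite signed measure $u\,q(h)(1+|h|^2)^{-N}dt$. Then $\rho$ annihilates every $(1+|z|^2)^NF(z)$. The functions $F$ are dense in the Schwartz space, so $\rho=0$. As $h$ has a Borel left inverse, $u\,q(h)=0$, and hence $u=0$. ∎

It remains to prove the correction lemma used for Theorem 3.2, whose notation we keep. The constants must not depend on the choice of norms.

**Lemma A.1.** *Give each $E_j$ a norm $|\cdot|_j$ that is equivalent to the uniform norm and at least as large. Use these norms to define the norm $\|\cdot\|$ of $\mathcal V(\mathcal X,\mathcal Y,\mathcal Z)$. Let $k$ be normalized, let (A.2) hold, and suppose that $|k_j(t)|_j\le K$ and $\|\theta_{lm}\|_\infty\le K$. There are $C,\delta_0>0$, depending only on $K,\mathcal X,\mathcal Y,\mathcal Z$, such that for every balanced $e$ with $\|e\|\le\delta_0$, some normalized $k'$ satisfies*
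$$Q(k')=Q(k)+e,\qquad\max_j\sup_t|k_j'(t)-k_j(t)|_j\le C\|e\|^{1/3}.$$

**Proof.** Below, $C$ denotes constants with the stated dependence. Tensor factors are always placed in the order $1,2,3$.

*Step 1: projections.* Put $\mu_l(\alpha)=\int v^l\alpha(v)\,dv$, $I_1=\{0\}$ and $I_2=I_3=\{0,1\}$. Let
$$E_j^0=\{\alpha\in E_j:\mu_l(\alpha)=0\text{ for all }l\in I_j\}.$$
Adding an $E_j^0$-valued map to $k_j$ preserves normalization. For $\mathbf l\in I_1\times I_2\times I_3$, write $\theta_{\mathbf l}=\theta_{l_2l_3}$. For every normalized triple, (A.2) says that
$$\int\theta_{\mathbf l}\prod_j\mu_{l_j'}(k_j)\,f\,dt=\mathbf 1\{\mathbf l=\mathbf l'\}.\tag{A.10}$$

For $l\in I_j$, set $h_{jl}=\int\theta_{\mathbf l}k_jf\,dt$, where $\mathbf l$ has $l$ in place $j$ and zeros elsewhere. Then $|h_{jl}|_j\le K^2$, and $\mu_{l'}(h_{jl})=\mathbf 1\{l=l'\}$ for $l'\in I_j$. Hence
$$\pi_j\alpha=\sum_{l\in I_j}\mu_l(\alpha)h_{jl}$$
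is a projection of norm at most $C$ with null space $E_j^0$. These projections stay fixed for the rest of the proof. For $J\subset\{1,2,3\}$, let
$$\Pi_J=\bigotimes_{j\in J}(1-\pi_j)\otimes\bigotimes_{j\notin J}\pi_j.$$
The $\Pi_J$ have norm at most $C$ and sum to the identity. Also, $\Pi_\emptyset e=0$ when $e$ is balanced.

*Step 2: oscillations.* Let $k$ be any normalized triple, and let $J$ have $n\ge1$ elements. Take finitely many numbers $\lambda_i>0$ with sum $\lambda$, vectors $\alpha_{ij}\in E_j^0$ with $|\alpha_{ij}|_j\le1$ for $j\in J$, and functions $\theta^{(i)}$ among the $\theta_{\mathbf l}$. We construct normalized triples $k^N$ within $C\lambda^{1/n}$ of $k$ such that
$$Q(k^N)-Q(k)\to\Delta:=\sum_i\lambda_i\int\theta^{(i)}\bigotimes_{j\in J}\alpha_{ij}\otimes\bigotimes_{j\notin J}k_j\ f\,dt.\tag{A.11}$$

Fix a continuous function $b\ge0$ on $[0,1]$ that vanishes at the endpoints and has $\int b^n=1$. Partition $[0,1]$ into intervals of lengths $\lambda_i/\lambda$. Divide the $i$th interval into equal pieces, one for each sign vector $\sigma\in\{-1,1\}^J$ with $\prod_j\sigma_j=1$. On the piece belonging to $\sigma$, let $s_{ij}$ be $\sigma_j\lambda^{1/n}$ times $b$, with the argument of $b$ rescaled to that piece. Let $s_{ij}$ vanish outside the $i$th interval, and extend it periodically.

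The product $\prod_{j\in J}s_{ij}$ has mean $\lambda_i$. The product over a nonempty proper subset of $J$ has mean zero, as one sees by flipping one sign inside the subset and one outside it. Products involving different values of $i$ vanish identically.

For $j\in J$, put
$$k_j^N(t)=k_j(t)+\sum_is_{ij}(Nt)\,\alpha_{ij},$$
except that for one fixed $j\in J$ the $i$th summand is also multiplied by $\theta^{(i)}(t)$. Leave the other kernels unchanged. At each $t$ at most one summand is nonzero, so the change has norm at most $C\lambda^{1/n}$. Expanding $Q(k^N)$ and applying Fejér's lemma to each term gives (A.11).

*Step 3: one round of corrections.* Suppose the current triple is bounded by $C$ and the current residual $e$ is balanced, with $\|e\|\le C$. Fix $J\ne\emptyset$. Applying $\Pi_J$ to a nearly optimal representation of $e$ gives
$$\Pi_Je=\sum_i\lambda_i\bigotimes_{j\in J}\alpha_{ij}\otimes\bigotimes_{j\notin J}h_{j,l_{ij}},\qquad\sum_i\lambda_i\le C\|e\|,$$
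with $\lambda_i$ and $\alpha_{ij}$ as in Step 2. Truncate the series, at an arbitrarily small cost in norm.

Let $\theta^{(i)}=\theta_{\mathbf l}$, where $l_j=l_{ij}$ for $j\notin J$ and $l_j=0$ for $j\in J$. The limit $\Delta$ in (A.11) then has three properties:

- $\|\Delta\|\le C\|e\|$;
- $\Pi_J\Delta$ equals the truncated series, by (A.10);
- $\Pi_{J'}\Delta=0$ unless $J'\supset J$, because $\pi_j\alpha_{ij}=0$.

Taking $N$ large, we therefore make the $J$ component of the residual arbitrarily small. The components with $J'\not\supset J$ change by arbitrarily little. The new residual is balanced and has norm at most $C\|e\|$, and the kernels move by at most $C\|e\|^{1/3}$.

Perform this operation for the seven nonempty sets $J$, in order of nondecreasing size. No set contains a later one, so the final residual is arbitrarily small. Thus, if the kernels are bounded by $K+1$ and $\|e\|\le1$, one round moves them by at most $C_1\|e\|^{1/3}$ and leaves a balanced residual of norm at most $\|e\|/8$. Here $C_1$ depends only on $K,\mathcal X,\mathcal Y,\mathcal Z$.

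*Step 4: iteration.* Let $\delta_0=\min(1,(2C_1)^{-3})$, and repeat Step 3. The successive changes sum to at most $2C_1\|e\|^{1/3}\le1$, so the bound $K+1$ holds at the start of every round. The kernels converge uniformly to a normalized triple $k'$, and the residuals tend to zero. Since $Q$ is continuous, $Q(k')=Q(k)+e$. ∎

## References

Allman, E. S., Matias, C. and Rhodes, J. A. (2009). Identifiability of parameters in latent structure models with many observed variables. *Ann. Statist.* **37** 3099–3132.

Andrews, D. W. K. (2017). Examples of $L^2$-complete and boundedly-complete distributions. *J. Econometrics* **199** 213–220.

Arellano, M., Blundell, R. and Bonhomme, S. (2017). Earnings and consumption dynamics: A nonlinear panel data framework. *Econometrica* **85** 693–734.

Cui, C. and Xu, G. (2026). Identifiability of latent variable models with flexible latent distributions. arXiv:2611.23052.

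Cunha, F., Heckman, J. J. and Schennach, S. M. (2010). Estimating the technology of cognitive and noncognitive skill formation. *Econometrica* **78** 883–931.

Deaner, B. (2023). Controlling for latent confounding with triple proxies. arXiv:2204.13815.

De Lellis, C. and Székelyhidi, L. (2009). The Euler equations as a differential inclusion. *Ann. of Math.* **170** 1417–1436.

Dunford, N. and Schwartz, J. T. (1971). *Linear Operators, Part III.* Wiley, New York.

Fan, J. (1991). On the optimal rates of convergence for nonparametric deconvolution problems. *Ann. Statist.* **19** 1257–1272.

Gassiat, E., Le Corff, S. and Lehéricy, L. (2022). Deconvolution with unknown noise distribution is possible for multivariate signals. *Ann. Statist.* **50** 303–323.

Guo, H., Ghassami, A., Shpitser, I. and Ogburn, E. L. (2026). Functional estimation under proxy-based full-law identification. arXiv:2609.15899.

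Hu, Y. (2025). Identification of multivariate measurement error models. arXiv:2512.02970.

Hu, Y. and Schennach, S. M. (2008). Instrumental variable treatment of nonclassical measurement error models. *Econometrica* **76** 195–216.

Hu, Y. and Shum, M. (2012). Nonparametric identification of dynamic models with unobserved state variables. *J. Econometrics* **171** 32–44.

Kotlarski, I. (1967). On characterizing the gamma and the normal distribution. *Pacific J. Math.* **20** 69–76.

Kruskal, J. B. (1977). Three-way arrays: Rank and uniqueness of trilinear decompositions, with application to arithmetic complexity and statistics. *Linear Algebra Appl.* **18** 95–138.

Miao, W., Geng, Z. and Tchetgen Tchetgen, E. J. (2018). Identifying causal effects with proxy variables of an unmeasured confounder. *Biometrika* **105** 987–993.

Nash, J. (1954). $C^1$ isometric imbeddings. *Ann. of Math.* **60** 383–396.

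Schennach, S. M. (2013). Regressions with Berkson errors in covariates—A nonparametric approach. *Ann. Statist.* **41** 1642–1668.

Schennach, S. M. (2020). Mismeasured and unobserved variables. In *Handbook of Econometrics* **7A** 487–565. Elsevier, Amsterdam.
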